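\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\mbox{}\hfill $\Box$\medskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\ep}{\epsilon}
\newcommand{\indlim}[1]{\mbox{``}\underset{#1}{\lim}\mbox{''}\,}

\title{Local cyclic homology of group Banach algebras of arbitrary countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine the local cyclic homology of $\ell^1(\Gamma)$ for every countable group $\Gamma$. It follows that the Bost assembly map is always rationally injective, and that groups with the rapid decay property satisfy the Novikov conjecture.
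\end{abstract}

\section{Introduction}

Local cyclic homology \cite{Pu1} is the target of a Chern character on the $K$-theory of Banach algebras. For the convolution algebra $\ell^1(\Gamma)$ of a discrete group, the Bost conjecture suggests that it should equal the homology of $\Gamma$ with coefficients in the span $\C\Gamma_{tors}$ of the torsion elements, on which $\Gamma$ acts by conjugation. Puschnigg confirmed this for word-hyperbolic groups \cite{Pu2}, \cite{Pu3} and for groups acting properly, isometrically and cocompactly on a $CAT(0)$-space \cite{Pu4}.

Curvature enters these calculations because long chains have to be replaced by short ones at a controlled cost, and geodesics provide a way to do this. In a general group no such control is available in any fixed degree, since filling functions may grow very fast. The analytic cyclic bicomplex, however, involves all degrees at once, and a loss in one degree can be compensated by passing to higher ones. We show that this makes every geometric hypothesis superfluous.

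\begin{theorem}\label{main}
For every countable group $\Gamma$ there is an isomorphism
\begin{equation}\label{iso}
HC_*^{loc}(\ell^1(\Gamma))\,\simeq\,H_*(\Gamma,\C\Gamma_{tors}),
\end{equation}
natural with respect to group homomorphisms. The right hand side is the algebraic direct sum over all degrees, graded by parity.
\end{theorem}

As in \cite{Pu4}, the isomorphism is obtained at the level of complexes, in the derived ind-category. The right hand side may now be infinite dimensional. Naturality allows us to compare \eqref{iso} with the assembly map
$\mu:K_*^\Gamma(\underline{E\Gamma})\to K_*(\ell^1(\Gamma))$ of Lafforgue \cite{La}.

\begin{theorem}\label{second}
Let $\Gamma$ be a countable group.
\begin{itemize}
\item[a)] The composition $ch\circ\mu:K_*^\Gamma(\underline{E\Gamma})\otimes\C\to HC_*^{loc}(\ell^1(\Gamma))$ is bijective. Thus $\mu$ is rationally injective and the complexified Chern character is surjective.
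\item[b)] If $\Gamma$ is finitely generated and has the rapid decay property, then the assembly map $K_*(B\Gamma)\to K_*(C^*_r(\Gamma))$ is rationally injective. Hence $\Gamma$ satisfies the Novikov conjecture on higher signatures.
\end{itemize}
\end{theorem}

Part b) is due to Connes and Moscovici \cite{CM} under the additional assumption that all cohomology classes have polynomial growth. Ji and Ogle \cite{JO} weakened this assumption to subexponential growth. Some hypothesis is needed in b), according to the counterexample in \cite{OA3}. We do not prove that the complexified Chern character is injective. By a), that statement is equivalent to the rational Bost conjecture.

The closest earlier result valid for all groups is the $\ell^1$-Bass conjecture, proved by OpenAI \cite{OA2} following \cite{OA1}. It says that the trace of an idempotent over $\ell^1(\Gamma)$ is supported on finitely many conjugacy classes of torsion elements. It is also a consequence of our calculation (Remark \ref{bass}). Our framework is the one found in \cite{OA2}: cyclic tuples are viewed as step paths in $\Gamma$, and one estimates Pfaffians of differential forms in the jump times. Averaging over several time scales, smooth selection of centers, and ordered time kernels which detect the twist of a path all occur there as well. In \cite{OA2} connections are chosen in large dimensions on the conjugacy classes to be excluded, and their curvature is bounded on average. For Theorem \ref{main} we have to treat the whole complex, including the classes which do contribute, such as that of the unit. We construct one form for all dimensions and all classes, bound its curvature pointwise, and turn these bounds into a chain homotopy. No result of \cite{OA1} or \cite{OA2} is used.

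Let us describe the argument. Cyclic cochains are replaced by circle-equivariant differential forms on the space of step paths. The localization principle of equivariant cohomology \cite{BV}, \cite{JP} contracts this complex wherever there is an invariant one-form $\eta$ which is positive along the circle orbits. The contraction is a geometric series in $d\eta$, so the powers of $d\eta$ must be small. We find such a form away from the paths which spend most of their time in a bounded set. It is built from Gibbs measures on $\Gamma$, in the spirit of Gromov's smoothing operators \cite{Gr}. The only geometric fact needed is that balls grow at most exponentially. What survives the localization is a union of Rips complexes.

Section 2 compares cyclic cochains with differential forms. The form $\eta$ is constructed in Section 3. Section 4 retracts the cyclic bicomplex onto Rips complexes, and Section 5 contains the proofs of the two theorems.

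\section{The cyclic de Rham complex}

In Sections 2--4 the group $\Gamma$ is finitely generated. We fix a multiple $|\cdot|$ of a word length so large that
\begin{equation}\label{growth}
\sum_{g\in\Gamma}e^{-|g|/4}\leq 2,
\end{equation}
and put $d_\Gamma(g,h)=|g^{-1}h|$. A closed ball $B(x,\rho)$ has at most $2e^{\rho/4}$ elements. The letter $c$ denotes absolute constants. Constants denoted by $C$ may depend on the chosen parameters, but never on a simplex or on the degree of a form.

\subsection{Cyclic simplices}

\begin{definition}
A {\bf cyclic $n$-simplex} is a tuple $\sigma=(g_0,\ldots,g_n)\in\Gamma^{n+1}$, with indices read modulo $n+1$. Its {\bf vertices} $x_i$, $i\in\Z$, are determined up to a common left translation by $x_{i-1}^{-1}x_i=g_i$. They satisfy $x_{i+n+1}=vx_i$ for an element $v\in\Gamma$, the {\bf twist}. We put
$$l_i=1+|g_i|,\qquad L=L(\sigma)=l_0+\ldots+l_n.$$
The simplex is {\bf $R$-small} if $\{x_i,\,i\in\Z\}$ has diameter at most $R$.
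\end{definition}

The twist of an $R$-small simplex has finite order. The face $d_i\sigma$ is obtained by omitting the vertices $x_j$ with $j\equiv i$. Taking faces does not increase $L$. A set of simplices is {\bf closed} if it is stable under faces and cyclic rotations. The $R$-small simplices form a closed set.

Put $\tau\sigma=(-1)^n(g_n,g_0,\ldots,g_{n-1})$ and
$${\mathcal N}=\sum_{j=0}^n\tau^j,\qquad b=\sum_{i=0}^n(-1)^id_i,\qquad b'=\sum_{i=0}^{n-1}(-1)^id_i,$$
with $b=0$ for $n=0$. The cyclic bicomplex $CC_*=CC_*(\C\Gamma)$ has as basis the algebraic forms $\sigma'=g_0dg_1\ldots dg_n$ of degree $n$ and $\sigma''=dg_0\ldots dg_n$ of degree $n+1$. Its differential $\partial=b+B$ is
\begin{equation}\label{diff}
\partial\sigma'=(b\sigma)'+({\mathcal N}\sigma)'',\qquad
\partial\sigma''=((1-\tau)\sigma)'-(b'\sigma)'',
\end{equation}
the term $({\mathcal N}\sigma)''$ being $B\sigma'$. The $R$-small simplices span a subcomplex $CC_*^R$.

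For $\ep>0$ let $\|\cdot\|_\ep$ be the weighted $\ell^1$-norm on $CC_*$ in which a basis element of degree $q$ has norm
\begin{equation}\label{norm}
\ep^q\,e^{\ep L(\sigma)}/\sqrt{q!}.
\end{equation}
Let $CC^*$ be the algebraic dual of $CC_*$. The dual norms, which may be infinite, are also denoted by $\|\cdot\|_\ep$.

\subsection{Forms on the space of paths}

Let $\Lambda_n=\{s\in\R^{n+1},\ s_0\leq\ldots\leq s_n\leq s_0+1\}$. Put $s_{i+n+1}=s_i+1$, $t_i=s_{i+1}-s_i$ and $\partial_i=\partial/\partial s_i$. An $n$-simplex $\sigma$ and a point $s\in\Lambda_n$ determine the {\bf path}
$$\gamma:\R\to\Gamma,\qquad\gamma(u)=x_i\ \text{ for }s_i\leq u<s_{i+1},$$
which satisfies $\gamma(u+1)=v\gamma(u)$. The flow of $\zeta=-\sum_i\partial_i$ replaces $\gamma(u)$ by $\gamma(u+a)$. We write $\iota$ for contraction with $\zeta$.

\begin{definition}
Let $\E$ be the algebra of families $\omega=(\omega_\sigma)$, where $\omega_\sigma$ is a smooth $\zeta$-invariant complex differential form on $\Lambda_n$ for each $n$-simplex $\sigma$, subject to two conditions. The family is invariant under a simultaneous shift of the indices of $\sigma$ and $s$. The restriction of $\omega_\sigma$ to $\{t_i=0\}\simeq\Lambda_{n-1}$ equals $\omega_{d_i\sigma}$. We grade $\E$ by parity and give it the differential $D=d+\iota$.
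\end{definition}

The norm of a tangent vector $\xi$ of $\Lambda_n$ is $|ds_0(\xi)|+\sum_{i=0}^n|dt_i(\xi)|$. For a $q$-form $\omega$, let $|\omega|$ be its pointwise norm as a multilinear form. For $J\subset\{0,\ldots,n\}$ put $\partial_J=(\partial_i)_{i\in J}$ and $l_J=\prod_{i\in J}l_i$.

\begin{lemma}\label{coeff}
If a $q$-form satisfies $|\omega(\partial_J)|\leq A\,l_J$ for all $J$ with $q$ elements, then
$|\omega|\leq A\,L^q/q!\leq A\,\delta^{-q}e^{\delta L}$ for every $\delta>0$.
\end{lemma}

\begin{proof}
The unit ball is the convex hull of $\pm\zeta$ and the vectors $\pm\frac12(\partial_{i+1}+\ldots+\partial_j)$, $0\leq i<j\leq n$. A matrix whose columns are indicator vectors of intervals has all its minors in $\{0,\pm1\}$. Hence $|\omega|\leq\sum_J|\omega(\partial_J)|$. Finally $\sum_Jl_J\leq L^q/q!$.
\end{proof}

For $\omega\in\E$ with homogeneous components $\omega^{(q)}$ we put
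$$
|\omega|_\ep=\sup_{\sigma,s,q}\frac{|\omega_\sigma^{(q)}(s)|}{\ep^q\sqrt{q!}\,e^{\ep L(\sigma)}},\qquad
\|\omega\|_\ep=|\omega|_\ep+|d\omega|_\ep .
$$
Forms of degrees $p$ and $q$ satisfy $|\omega\wedge\omega'|\leq\binom{p+q}{p}|\omega||\omega'|$. Therefore
\begin{equation}\label{wedge}
|\omega\wedge\omega'|_{2\ep}\leq|\omega|_\ep\,|\omega'|_\ep .
\end{equation}

\begin{definition}
A linear operator $A$ between spaces of cochains or forms is {\bf local} if it preserves the property of vanishing on any given closed set of simplices. It is {\bf admissible} if in addition, for every $\ep>0$, there are $\ep'>0$ and $C$ with $\|A\omega\|_\ep\leq C\|\omega\|_{\ep'}$.
\end{definition}

Factors which grow exponentially in the degree are absorbed by a change of $\ep$. Thus $b$, $B$, $d$ and $\iota$ are admissible. So is multiplication by the form $\theta=-\sum_{i=0}^nt_i\,ds_i\in\E$, which satisfies $\iota\theta=1$, $|\theta|\leq1$ and $|d\theta|\leq2$.

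\subsection{The comparison}

Define $I:\E\to CC^*$ by
$$
I\omega(\sigma')=(-1)^n\!\!\int\limits_{0=s_0\leq\ldots\leq s_n\leq1}\!\!\omega_\sigma,\qquad
I\omega(\sigma'')=(-1)^{n+1}\!\!\int\limits_{0\leq s_0\leq\ldots\leq s_n\leq1}\!\!\omega_\sigma,
$$
with the orientations $ds_1\ldots ds_n$ and $ds_0\ldots ds_n$. Stokes' theorem and \eqref{diff} give $Id=bI$. The cells $\{s_{i-1}\leq0\leq s_i\}$, $-n\leq i\leq 0$, belong to the rotations of $\sigma''$ and tile $\{0\leq s_0\leq1\}\subset\Lambda_n$. Since $\omega$ is invariant, this gives $I\iota=BI$. Thus $I$ is a chain map. It is admissible because a cell of dimension $q$ has volume $1/q!$ and the vectors $\partial_i$ have norm at most $3$.

\begin{prop}\label{derham}
There are an admissible chain map $I':CC^*\to\E$ and an admissible odd operator $H_0$ on $CC^*$ such that $id-II'=\partial H_0+H_0\partial$.
\end{prop}

\begin{proof}
We work in the homotopy category of complexes over the additive category whose morphisms are the admissible operators. Let $CC^*_{cyc}$ consist of the cochains which vanish on all $\sigma''$ and are $\tau$-invariant on the $\sigma'$. Then $I$ maps the first of the exact sequences
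\begin{gather*}
0\to\ker\iota\to\E\overset{\iota}{\to}(\ker\iota)[1]\to0,\\
0\to\ker B\to CC^*\overset{B}{\to}CC^*_{cyc}[1]\to0
\end{gather*}
to the second. Both have admissible linear sections. For the first, multiply by $\theta$. For the second, send $\phi$ to the cochain $\sigma'\mapsto0$, $\sigma''\mapsto\phi(\sigma')/(n+1)$. Hence both define distinguished triangles.

The inclusion $CC^*_{cyc}\to\ker B$ is split by cyclic averaging. By \eqref{diff} its cokernel is the cone of the isomorphism which $1-\tau$ induces from the functions on simplices modulo invariant ones onto $\ker{\mathcal N}$. The inverse $-\frac1{n+1}\sum_jj\tau^j$ is admissible, so this inclusion is a homotopy equivalence. By the five lemma it remains to show that $I:\ker\iota\to CC^*_{cyc}$ is one.

The elements of $\ker\iota$ are compatible families of forms on the standard simplices with barycentric coordinates $t_0,\ldots,t_n$. For $\phi\in CC^*_{cyc}$ let $\phi(i_0,\ldots,i_q)$ be the alternating function whose value at increasing indices is the value of $\phi$ on the corresponding face of $\sigma$. Let $h_i$ be the Poincar\'e homotopy operator for the linear contraction to the $i$-th vertex. Put
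\begin{align*}
W\phi&=\sum_{q}\sum_{i_0,\ldots,i_q}\phi(i_0,\ldots,i_q)\,t_{i_0}dt_{i_1}\ldots dt_{i_q},\\
h\omega&=\sum_{k}\pm\sum_{i_0,\ldots,i_k}t_{i_0}dt_{i_1}\ldots dt_{i_k}\wedge h_{i_k}\ldots h_{i_0}\omega .
\end{align*}
Dupont's theorem (\cite{Du}, see also \cite{Ge}, Section 3) states that, for suitable signs depending only on $k$, these operators commute with restriction to faces and satisfy
$$dW=Wb,\qquad IW=id,\qquad id-WI=dh+hd.$$
We have used the anticommutativity of the $h_i$ to sum over all orderings of the indices. In this form the operators visibly commute with rotations.

For forms $\omega_i$ of degree $p$ one has $|\sum_idt_i\wedge\omega_i|\leq(p+1)\max_i|\omega_i|$. Hence $|W\phi|\leq q!\max|\phi(i_0,\ldots,i_q)|$ in degree $q$, and $W$ is admissible. On $q$-forms, $h_i$ has norm at most $2/q$ for the supremum norm. The $k$-th term of $h$ therefore has norm at most
$$\frac{(q-1)!}{(q-k-1)!}\cdot2^{k+1}\frac{(q-k-1)!}{q!}\leq 2^{k+1},\qquad 0\leq k<q.$$
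So $\sup|h\omega|\leq2^{q+1}\sup|\omega|$ on each simplex. The homotopy formula bounds $dh\omega$, and $h$ is admissible.
\end{proof}

\section{A one-form of small curvature}

\begin{definition}
A path with twist $v$ is {\bf $R$-concentrated} if it spends at least $3/4$ of a period in a $v$-invariant subset of $\Gamma$ of diameter at most $R$.
\end{definition}

In this section we construct a one-form $\eta$ such that the powers of $d\eta$ are small and $\iota\eta>2$ at all paths which are not $R$-concentrated. It has two kinds of ingredients. The first detects paths which spread out quickly as the time scale grows. The second applies to the remaining paths, which have a well defined approximate position on a time scale containing many jumps.

\subsection{Gibbs measures}

Let $\kappa_T(u)=(4\pi T)^{-1/2}e^{-u^2/4T}$ be the heat kernel. For a path $\gamma$, $u\in\R$ and $T>0$ put
\begin{gather*}
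V_{u,T}(g)=\int_\R\kappa_T(u-w)\,d_\Gamma(g,\gamma(w))\,dw,\qquad
\Phi_{u,T}=-\log\sum_ge^{-V_{u,T}(g)},\\
\nu_{u,T}(g)=e^{\Phi_{u,T}-V_{u,T}(g)},\qquad S(T)=\int_0^1\Phi_{u,T}\,du .
\end{gather*}
Indices are dropped when no confusion can arise, and a dot denotes $\partial/\partial u$. Jensen's inequality and \eqref{growth} give $\sum_ge^{-V(g)/2}\leq2$. Therefore
\begin{equation}\label{phi}
\tfrac12\min V-1\,\leq\,\Phi\,\leq\,\min V .
\end{equation}
The function $V(g)-d_\Gamma(g,x_0)$ and all its derivatives in $(s,u,T)$ are locally bounded, uniformly in $g$. So the probability measure $\nu_{u,T}$ is a smooth $\ell^1$-valued function, and we may differentiate under the sums below. One has $\nu_{u+1,T}=v\nu_{u,T}$, $\iota dV=\dot V$ and $\iota d\nu=\dot\nu$.

All forms constructed in this section depend only on the path, and are unchanged by left translation and by translation of time. They therefore belong to $\E$.

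Let $T\leq1$, and write $\overline f(u)=\sum_{j\in\Z}|f(u+j)|$. Then $\int_0^1\overline f=\|f\|_1$ and $\overline f\leq\|f\|_1+\|\dot f\|_1$. In particular $\overline{\kappa_T}\leq2T^{-1/2}$ and $\overline{\dot\kappa_T}\leq c/T$. The triangle inequality gives
\begin{equation}\label{der}
|\partial_iV|\leq l_i\,\overline{\kappa_T}(u-s_i),\quad
|\partial_i\log\nu|\leq2l_i\,\overline{\kappa_T}(u-s_i),\quad
|\partial_i\dot V|\leq l_i\,\overline{\dot\kappa_T}(u-s_i).
\end{equation}
For a real one-form $\xi$ and a set $J$ of $q$ indices put $|\xi|_J^2=\sum_{i\in J}\xi(\partial_i)^2/l_i^2$. By \eqref{der},
\begin{equation}\label{l2}
\int_0^1\sup_g|d\log\nu(g)|_J^2\,du\leq8q\,T^{-1/2},\qquad
\int_0^1\sup_g|d\dot V(g)|_J^2\,du\leq cq\,T^{-3/2}.
\end{equation}
Hadamard's inequality reads
\begin{equation}\label{had}
|(\xi_1\wedge\ldots\wedge\xi_q)(\partial_J)|\leq l_J\,|\xi_1|_J\cdots|\xi_q|_J .
\end{equation}

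\begin{lemma}\label{spread}
The function $S$ is nondecreasing, with $\frac{dS}{dT}=\int_0^1{\rm Var}_\nu(\dot V)\,du$. Moreover $|\partial_iS(T)|\leq l_i$, $S(T)\leq2L\sqrt T$, and
\begin{equation}\label{near}
\int_0^1V_{u,T}(\gamma(u))\,du\leq6\,(S(T)+1).
\end{equation}
\end{lemma}

\begin{proof}
Since $V$ solves the heat equation, $\partial\Phi/\partial T=\sum_g\nu(g)\ddot V(g)=\ddot\Phi+{\rm Var}_\nu(\dot V)$. As $\Phi$ is periodic, the first assertion follows. The bound on $\partial_iS$ follows from \eqref{der}. The bound on $S$ follows from $\Phi_u\leq V_u(\gamma(u))$ and $\int_0^1d_\Gamma(\gamma(u),\gamma(u+z))\,du\leq L|z|$. Finally, the triangle inequality gives
$$\iint\kappa_T(u-w)\kappa_T(u-w')\,d_\Gamma(\gamma(w),\gamma(w'))\,dw\,dw'\leq2\min V_{u,T}.$$
The integral of the left hand side over a period is $\int_0^1V_{w,2T}(\gamma(w))\,dw$. Now use $\kappa_T\leq\sqrt2\,\kappa_{2T}$ and \eqref{phi}.
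\end{proof}

\subsection{Two curvature estimates}

\begin{lemma}\label{alpha}
For $T\leq1$ and $r\geq2$ the one-form
$$\alpha_{T,r}=-\frac1r\int_{T/r^6}^T\int_0^1\sum_g\dot V_{u,T'}(g)\,d\nu_{u,T'}(g)\,du\,dT'$$
satisfies $|\alpha_{T,r}|\leq8L^2$ and
$$\iota\alpha_{T,r}=\frac{S(T)-S(T/r^6)}r,\qquad
|(d\alpha_{T,r})^k(\partial_J)|\leq l_J\,k!\left(\frac{c\log r}r\right)^k .$$
\end{lemma}

\begin{proof}
We have $|\dot V|=|\sum_i\partial_iV|\leq2L\,T'^{-1/2}$, so the first bound follows from \eqref{der} and Lemma \ref{coeff}. The formula for $\iota\alpha_{T,r}$ follows from $-\sum_g\dot V\dot\nu={\rm Var}_\nu(\dot V)$ and Lemma \ref{spread}. Further,
$$d\alpha_{T,r}=-\frac1r\int_{T/r^6}^T\int_0^1\sum_g\nu(g)\,d\dot V(g)\wedge d\log\nu(g)\,du\,dT'.$$
Expand the $k$-th power and apply \eqref{had}, then the Cauchy--Schwarz inequality and \eqref{l2} with $q=2k$. The result is at most $l_J\big(\frac{ck}r\int_{T/r^6}^TdT'/T'\big)^k$. Finally $k^k\leq e^kk!$.
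\end{proof}

\begin{lemma}\label{beta}
Let $F:\ell^1(\Gamma,\R)\to\ell^2(\Gamma,\R)$ be smooth and equivariant under left translation. Suppose that at every probability measure $F$ has norm at most $1$ and its derivative has norm at most $A$. For $T\leq 1$ put $F_u=F(\nu_{u,T})$ and
$$\beta_{T,F}=\int_0^1\iint_{a<u<w<a+1}\big(\langle F_w,dF_u\rangle-\langle F_u,dF_w\rangle\big)\,du\,dw\,da .$$
Then $|\beta_{T,F}|\leq4AL$ and
$$\iota\beta_{T,F}=\int_0^1\!\!\int_0^1\|F_u-F_{u+z}\|^2\,du\,dz,\qquad
|(d\beta_{T,F})^k(\partial_J)|\leq l_J\left(\frac{128A^2}{\sqrt T}\right)^k .$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{der}. Put $f(z)=\int_0^1\langle F_u,F_{u+z}\rangle\,du$. The integrand is periodic in $u$, since $F_{u+1}=vF_u$. Hence
$$\iota\beta_{T,F}=-2\int_0^1(1-z)f'(z)\,dz=2\int_0^1(f(0)-f(z))\,dz,$$
which is the stated formula.

For $0<u<2$ and $g\in\Gamma$ let $e_u(g)\in\ell^2(\Gamma)\otimes L^2[0,1]$ be the tensor product of the derivative of $F$ at $\nu_u$ in the direction $\delta_g$ with the indicator function of $\{a,\ a<u<a+1\}$. Then $\|e_u(g)\|\leq A$ and
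$$d\beta_{T,F}=-2\iint_{0<u<w<2}\sum_{g,g'}\langle e_u(g),e_w(g')\rangle\,d\nu_u(g)\wedge d\nu_w(g')\,du\,dw .$$
Sorting the times in the $k$-th power shows that $(d\beta_{T,F})^k$ equals
$$(-2)^kk!\int\limits_{0<u_1<\ldots<u_{2k}<2}\ \sum_{y_1,\ldots,y_{2k}}{\rm Pf}\big(\langle e_{u_i}(y_i),e_{u_j}(y_j)\rangle\big)_{i<j}\
d\nu_{u_1}(y_1)\wedge\ldots\wedge d\nu_{u_{2k}}(y_{2k}).$$
By Wick's formula, the Pfaffian is the vacuum expectation of the product of the Clifford multiplications by the vectors $e_{u_i}(y_i)$ on the exterior algebra. Clifford multiplication by $e$ has norm $\|e\|$, so the Pfaffian is at most $A^{2k}$ in absolute value. (Compare the bounds for time-ordered kernels in \cite{PS}.) Now write $d\nu=\nu\,d\log\nu$ and apply \eqref{had} and \eqref{l2}:
\begin{align*}
|(d\beta_{T,F})^k(\partial_J)|&\leq l_J\,\frac{2^kk!\,A^{2k}}{(2k)!}\left(\int_0^2\sup_g|d\log\nu_u(g)|_J\,du\right)^{2k}\\
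&\leq l_J\,\frac{k!\,k^k}{(2k)!}\left(\frac{128A^2}{\sqrt T}\right)^k.
\end{align*}
Since $k!\,k^k\leq(2k)!$, the lemma follows.
\end{proof}

Fix a smooth function $\psi:\R\to[0,1]$ which vanishes on $(-\infty,3/5]$ and equals $1$ on $[3/4,\infty)$. The next lemma is a variant of the selection of centers in \cite{OA2}.

\begin{lemma}\label{center}
For every integer $\rho\geq2$ there is a map $F^\rho$ as in Lemma \ref{beta}, with $A=c\rho$, which has the following property. If $\nu$ is a probability measure with $\nu(B(o,\rho))\geq3/4$, then $F^\rho(\nu)$ is supported in $B(o,2\rho)$ and $\|F^\rho(\nu)\|^2\geq1/2$.
\end{lemma}

\begin{proof}
Put $f_g=\psi(\nu(B(g,\rho)))$, $G=(f_g^{\,\rho})_{g\in\Gamma}$ and $F^\rho(\nu)=G/\sqrt{1+\|G\|^2}$. Locally in $\ell^1$ only finitely many $f_g$ are nonzero, so this map is smooth. Two balls of probability greater than $1/2$ intersect. This proves the assertion on the support, and $f_o=1$ gives the lower bound on the norm. It also shows that, for any probability measure, at most $2e^{\rho/2}\leq4^\rho$ of the $f_g$ are nonzero. Separating the terms with $f_g\geq1/2$ from the others, we find
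$$\sum_gf_g^{\,2\rho-2}\leq4\|G\|^2+4.$$
So the derivative of $G$ has norm at most $2\rho\,\|\psi'\|_\infty\sqrt{1+\|G\|^2}$. The derivative of $G\mapsto G/\sqrt{1+\|G\|^2}$ has norm at most $1/\sqrt{1+\|G\|^2}$.
\end{proof}

\subsection{The construction}

\begin{theorem}\label{eta}
For every $\ep>0$ there are $R>0$ and a real one-form $\eta\in\E$ such that
\begin{itemize}
\item[a)] $|\eta|_\ep<\infty$ and $\sup_k|(d\eta)^k|_\ep<\infty$,
\item[b)] every path at which $\iota\eta\leq2$ is $R$-concentrated.
\end{itemize}
\end{theorem}

\begin{proof}
Let $r\geq2$ be an integer, to be fixed in Step 2. Put
$$\rho=10^4r,\quad\rho'=400\rho,\quad n_0=\#B(e,2\rho'),\quad M=128\,n_0^3,\quad R=4\rho'+8\rho .$$

\noindent{\bf Step 1: Choice of the time scale.}
Put $T_j=4^{-j}$ and
$$\ell=\sum_{j\geq0}\psi\big(S(T_j/r^6)\big).$$
By Lemma \ref{spread} the $j$-th term vanishes on a simplex unless $2^j\leq4L/r^3$. So $\ell$ is a smooth function in $\E$, and $|d\ell|\leq cL^2$. Choose a smooth $\chi\geq0$ with compact support in $(-1,1)$ whose integer translates sum to $1$. The functions $\chi_j=\chi(\ell-j)$, $j\geq0$, form a partition of unity. Wherever $|\ell-j|<1$ we have
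\begin{equation}\label{scale}
S(T_j/r^6)\leq1,\qquad T_j^{-1/2}\leq1+8L/r^3 .
\end{equation}
Indeed, if the first inequality failed, the monotonicity of $S$ would give $\ell\geq j+1$. The second is clear for $j=0$. For $j\geq1$, the inequality $\ell>j-1$ forces a term of index at least $j-1$ to be nonzero.

Let ${\rm inc}:\ell^1\to\ell^2$ be the inclusion, and define
\begin{equation}\label{defeta}
\eta=\sum_{j\geq0}\chi_j\,\eta_j+M\beta_{1,{\rm inc}},\qquad
\eta_j=\alpha_{T_j,r}+200\,\beta_{T_j,F^\rho}.
\end{equation}

\noindent{\bf Step 2: Proof of a).}
We have $|\eta|\leq CL^2$, so $|\eta|_\ep<\infty$. At any point at most two indices $j$ contribute to $d\eta$. Thus $d\eta$ is a sum of at most seven terms $\omega$ of the types
$$\chi_j\,d\alpha_{T_j,r},\qquad200\chi_j\,d\beta_{T_j,F^\rho},\qquad M\,d\beta_{1,{\rm inc}},\qquad d\chi_j\wedge\eta_j .$$
Put $\delta=\ep/7$. We claim that for large $r$ each of them satisfies
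\begin{equation}\label{tame}
|\omega^k|\leq C\,k!\,\delta^{2k}e^{\delta L}\qquad\text{for all }k\geq 0,
\end{equation}
with $C$ independent of $j$. The last type has square zero and norm at most $CL^4$, so the claim is clear for it. For the others it suffices, by Lemma \ref{coeff} with $\delta/2$, to show
$$|\omega^k(\partial_J)|\leq C\,l_J\,k!\,\delta_1^k\,e^{\delta L/2},\qquad\delta_1=\delta^4/4 .$$
For the first type this holds by Lemma \ref{alpha} once $r$ is large. For the second and third types, Lemma \ref{beta} gives a bound
$$l_J\,x^k\leq l_J\,k!\,\delta_1^k\,e^{x/\delta_1}.$$
For the third type $x=128M$ is a constant. For the second type \eqref{scale} gives $x\leq cr^2T_j^{-1/2}\leq cr^2+8cL/r$, so that $e^{x/\delta_1}\leq Ce^{\delta L/2}$ once $r$ is large. This proves \eqref{tame}, and we now fix $r$.

The exponential of $d\eta$ is the product of the exponentials of its terms. So \eqref{tame} and the multinomial theorem give
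$$|(d\eta)^k|/k!\leq C\,(7\delta)^{2k}e^{7\delta L}.$$
As $k!\leq\sqrt{(2k)!}$, assertion a) follows.

\medskip\noindent{\bf Step 3: Concentration during one period.}
Suppose that $\iota\eta\leq2$ at the path $\gamma$. All forms in \eqref{defeta} have nonnegative contraction with $\zeta$. Hence $\iota\beta_{1,{\rm inc}}\leq2/M$, and $\iota\eta_j\leq2$ for some $j$ with $\chi_j>0$. Put $T=T_j$. Lemma \ref{alpha} and \eqref{scale} give $S(T)\leq2r+1$, and moreover $\iota\beta_{T,F^\rho}\leq1/100$.

Let $a(u)=V_{u,T}(\gamma(u))$. By \eqref{near} its mean is at most $24r$. Call $u$ good if $a(u)\leq2400r$. The other times have measure at most $1/100$ per period. We have $V_{u,T}(g)\geq d_\Gamma(g,\gamma(u))-a(u)$ and $\Phi_{u,T}\leq a(u)$. Hence
$$\nu_{u,T}(g)\leq e^{2a(u)-d_\Gamma(g,\gamma(u))}.$$
For good $u$, the mass outside $B(\gamma(u),\rho)$ is therefore at most $2e^{2a(u)-\rho/2}\leq1/4$.

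If $u$ and $u+z$ are good and $d_\Gamma(\gamma(u),\gamma(u+z))>4\rho$, then Lemma \ref{center} gives $\|F^\rho_u-F^\rho_{u+z}\|^2\geq1$. By Lemma \ref{beta}, the set of all $(u,z)\in[0,1]^2$ with $d_\Gamma(\gamma(u),\gamma(u+z))>4\rho$ thus has measure at most $3/100$. By periodicity the same holds with $-z$ in place of $z$. So there is a time $u_0$ such that, with $o=\gamma(u_0)$,
\begin{equation}\label{period}
{\rm meas}\,\{w\in[u_0-1,u_0+1],\ \gamma(w)\notin B(o,4\rho)\}\leq6/100 .
\end{equation}
In particular, for some $w$ both $\gamma(w)$ and $\gamma(w+1)=v\gamma(w)$ lie in $B(o,4\rho)$. Hence $d_\Gamma(o,vo)\leq8\rho$.

\medskip\noindent{\bf Step 4: The orbit of the twist.}
Let $Z$ be the periodic set which coincides on $[u_0,u_0+1)$ with the exceptional set in \eqref{period}. Let $u\in[u_0,u_0+1]$. For the measure $\kappa_1(u-w)dw$, the set $Z$ has mass at most $12/100$, since $\overline{\kappa_1}\leq2$. The set $\{|w-u|>4\}$ has mass at most $1/8$, by Chebyshev's inequality. The remaining times have mass at least $3/4$, and at these times $\gamma(w)\in B(o,44\rho)$. Therefore
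$$V_{u,1}(g)-V_{u,1}(o)\geq\tfrac12d_\Gamma(g,o)-88\rho .$$
By \eqref{phi} and \eqref{growth}, $\nu_{u,1}(B(o,\rho'))\geq1-2e^{88\rho-\rho'/4}\geq3/4$.

Compare both $\nu_{u,1}$ and $\nu_{u+1,1}$ with $\nu_{u+z,1}$ and integrate over $z$. This gives
$$\int_{u_0}^{u_0+1}\|\nu_{u,1}-v\nu_{u,1}\|_2^2\,du\leq4\,\iota\beta_{1,{\rm inc}}\leq8/M .$$
Choose $u$ for which the integrand is at most $8/M$, and put $\nu=\nu_{u,1}$. For $0\leq k\leq n_0$, the masses which $\nu$ and $v^k\nu$ give to $B(o,\rho')$ differ by at most $k\sqrt{8n_0/M}\leq1/4$. So $v^k\nu$ gives mass at least $1/2$ to $B(o,\rho')$ and at least $3/4$ to $B(v^ko,\rho')$. Hence $v^ko\in B(o,2\rho')$.

Two of these $n_0+1$ points must coincide. So $v$ has order at most $n_0$, and the whole orbit of $o$ lies in $B(o,2\rho')$. The $v$-invariant set $\bigcup_kB(v^ko,4\rho)$ has diameter at most $R$, and \eqref{period} shows that $\gamma$ is $R$-concentrated.
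\end{proof}

\section{The basic retractions}

\subsection{Localization at small simplices}

\begin{lemma}\label{retract}
Let $R>0$. There is a $\zeta$-invariant family $O$ of open subsets of the spaces $\Lambda_n$, compatible with faces and rotations, which contains all $R$-concentrated paths. There is an odd local operator $P$ from $\E$ to compatible invariant forms on $O$ such that
\begin{itemize}
\item[a)] $\sup|(P\omega)_\sigma|\leq c^q\sup|\omega_\sigma|$ for forms of degree $q$,
\item[b)] $DP\omega+PD\omega=\omega$ on $O$, if $\omega$ vanishes on the $2R$-small simplices.
\end{itemize}
\end{lemma}

\begin{proof}
For $0\leq i\leq n$ let $m_i$ be the sum of those $t_j$, $0\leq j\leq n$, for which $\sup_kd_\Gamma(x_i,v^kx_j)\leq R$. Put $m=\sum_it_i\psi(m_i)$ and $O=\{m>1/2\}$. At an $R$-concentrated path $m\geq3/4$.

Define $p:O\to\Lambda_n$, $s\mapsto s^*$, by
$$t_i^*=t_i\psi(m_i)/m,\qquad\sum_{i=0}^nt_i(s_i^*-s_i)=0 .$$
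This map commutes with translations, rotations and the inclusions of faces. We have $|dm_i|\leq1$ and $s_0^*-s_0=-\sum_it_i\sum_{j<i}(t_j^*-t_j)$. So the derivative of $p$ and the vector $s^*-s$ have norm bounded by an absolute constant.

Let $P$ be the de Rham homotopy operator of the affine homotopy from $p$ to the inclusion. It satisfies a) and anticommutes with $\iota$, so that $DP+PD=id-p^*$. Near a given point, $p$ takes values in the face spanned by the vertices with $m_i>1/2$ at that point. For two such vertices the sums $m_i$ have a term in common, so this face is $2R$-small. Hence $p^*\omega=0$ for $\omega$ as in b).
\end{proof}

\begin{theorem}\label{loc}
For every $\ep>0$ there are $R,\ep',C>0$ and an odd linear operator $H$ on $CC_*$ with the following properties. It preserves all subcomplexes $CC_*^{R'}$, it satisfies $\|H\xi\|_{\ep'}\leq C\|\xi\|_\ep$, and
$$(id-\partial H-H\partial)(CC_*)\subset CC_*^{2R}.$$
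\end{theorem}

\begin{proof}
Take $\eta$ and $R$ from Theorem \ref{eta}, applied with $\ep/8$. Put $E=\iota\eta$. Where $E>0$, the $D$-closed form $D\eta=E+d\eta$ has the inverse $\sum_kE^{-k-1}(-d\eta)^k$. This sum is finite on each simplex. Define
\begin{align*}
\vartheta&=\psi(E/2)\,\eta\wedge(D\eta)^{-1},\\
\Theta&=1-D\vartheta=1-\psi(E/2)-\tfrac12\psi'(E/2)\,dE\wedge\eta\wedge(D\eta)^{-1}.
\end{align*}
The inverse is used only where $E\geq1$, and $dE=-\iota d\eta$. So Theorem \ref{eta} a) and \eqref{wedge} show that $|\vartheta|_{\ep/2}$ and $|\Theta|_{\ep/2}$ are finite. The form $\Theta$ is $D$-closed and supported in $\{E\leq2\}$, which lies in $O$ by Theorem \ref{eta} b). Therefore
$$K\omega=\vartheta\wedge\omega+\Theta\wedge P\omega$$
defines a local operator on $\E$. By \eqref{wedge} and Lemma \ref{retract} a), $|K\omega|_\ep\leq C|\omega|_{\ep''}$ for some $\ep''>0$. If $\omega$ vanishes on the $2R$-small simplices, then
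$$DK\omega+KD\omega=(D\vartheta+\Theta)\wedge\omega=\omega .$$

Put $H^*=H_0+IKI'$, in the notation of Proposition \ref{derham}. This operator is local, and $\partial H^*+H^*\partial$ is the identity on cochains which vanish on $CC_*^{2R}$. The operators $I$, $I'$ and $H_0$ are admissible and do not depend on $\ep$. So, after carrying out the construction of $K$ with a smaller value of $\ep$, we obtain $\|H^*\phi\|_\ep\leq C\|\phi\|_{\ep'}$ for some $\ep'>0$.

Every simplex lies in a finite closed set. By locality, $H^*$ is therefore the transpose of an operator $H$ on $CC_*$ which preserves the span of each closed set. The assertions follow by duality.
\end{proof}

\subsection{Rips complexes}

Let $CC_{*,\ep}$ and $CC_{*,\ep}^R$ be the completions of $CC_*$ and $CC_*^R$ for the norms $\|\cdot\|_{\ep'}$, $\ep'<\ep$. They are Fr\'echet complexes. We form the ind-complexes
$${\mathcal C}_*(\Gamma)=\indlim{\ep\to0}CC_{*,\ep},\qquad
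{\mathcal C}_*^R(\Gamma)=\indlim{\ep\to0}CC_{*,\ep}^R .$$

For $v\in\Gamma_{tors}$ let $U$ be the subgroup generated by $v$, and let $Z_v$ be its centralizer. Let $\Delta^R(v)$ be the simplicial complex whose simplices are the finite sets of cosets $Ux$ with union of diameter at most $R$. Using oriented simplicial chains, put
$$C_*^R(\Gamma)=\Big(\bigoplus_{v\in\Gamma_{tors}}C_*(\Delta^R(v),\C)\Big)_\Gamma .$$
This complex is finite dimensional, because balls are finite. The union of the $\Delta^R(v)$ is the full simplex on $U\backslash\Gamma$, on which $Z_v$ acts with finite stabilizers. Its chain complex is thus a projective resolution of the $Z_v$-module $\C$. With Shapiro's lemma we get
\begin{equation}\label{hom}
\varinjlim_RH_*(C_*^R(\Gamma))=\bigoplus_{[v]\subset\Gamma_{tors}}H_*(Z_v,\C)=H_*(\Gamma,\C\Gamma_{tors}).
\end{equation}
For a simplex with twist $v\in\Gamma_{tors}$, let $\pi(\sigma')=[Ux_0,\ldots,Ux_n]$ in the summand of $v$, and let $\pi(\sigma'')=0$. As $\pi((\tau\sigma)')=\pi(\sigma')$, formula \eqref{diff} shows that $\pi$ is a chain map.

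\begin{prop}\label{rips}
For every $R$, the map $\pi:{\mathcal C}_*^R(\Gamma)\to C_*^R(\Gamma)$ is a chain homotopy equivalence of ind-Fr\'echet complexes.
\end{prop}

\begin{proof}
An $R$-small $n$-simplex has $L\leq(R+1)(n+1)$. So we may drop the factor $e^{\ep L}$ from \eqref{norm} without changing the ind-complex. All complexes below are completed in this way.

Let $Y$ be a nonempty $v$-invariant set of diameter at most $R$. Let $CC(v,Y)$ be the complex defined by \eqref{diff} on the vertex sequences in $Y$ with twist $v$, taken modulo $U$. We claim that its augmentation, which sends each basis element of degree zero to $1$, is a homotopy equivalence onto $\C$.

Let $k(x_0,\ldots,x_n)$ be the average of $(o,x_0,\ldots,x_n)$ over $o\in Y$. This operator contracts $b'$, and it contracts $b$ on the kernel of the augmentation. Put $h\sigma'=(k\sigma)'$ and $h\sigma''=-(k\sigma)''$. On the kernel of the augmentation we find
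\begin{equation}\label{pert}
\partial h+h\partial=id+h_1+(Bh+hB),
\end{equation}
where $h_1\sigma'=0$ and $h_1\sigma''=((\tau k-k\tau)\sigma)'$. The operator $h_1$ has square zero and norm at most $2$. The operator $Bh+hB$ raises the degree $q$ by two and has $\ell^1$-norm at most $2q+3$. So its norm for $\|\cdot\|_\ep$ is at most $3\ep^2$. For small $\ep$ the null-homotopic chain map \eqref{pert} is therefore invertible, which proves the claim.

Consequently $\pi$ is a homotopy equivalence from $CC(v,Y)$ to the chain complex of the simplex on $U\backslash Y$. Filter both sides by the number of cosets which occur among the vertices. The filtrations are finite and linearly split. The associated graded map is the direct sum of maps $\pi_{v,Y'}$, $Y'\subset Y$, between the subquotients spanned by the simplices with vertex set exactly $Y'$. By induction on the size of $Y$ and the five lemma, each $\pi_{v,Y}$ is a homotopy equivalence.

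The stabilizer of $(v,Y)$ in $\Gamma$ is finite. By averaging, $\pi_{v,Y}$ remains a homotopy equivalence on its coinvariants. Finally, filter ${\mathcal C}_*^R(\Gamma)$ and $C_*^R(\Gamma)$ in the same way. The associated graded map is the sum of these maps of coinvariants over the finitely many $\Gamma$-orbits of pairs $(v,Y)$. The five lemma completes the proof.
\end{proof}

\section{Analytic and local cyclic homology}

We use the definitions of \cite{Pu1} and \cite{Pu4}, Section 5. For a Banach algebra $A$, the ind-complex $CC_*^\omega(A)$ is the formal limit, as $N\to\infty$, of the completions of $CC_*(A)$ for the projective tensor norms multiplied in degree $q$ by $(1+q)^kN^{-q}/\lfloor q/2\rfloor!$, $k\geq0$. The analytic cyclic bicomplex ${\mathcal{CC}}_*(A)$ is the limit of the $CC_*^\omega(A')$ over the compact homomorphisms $A'\to A$. The direct limit of its homology groups is $HC_*^{loc}(A)$.

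An ind-complex is weakly contractible if every morphism from a constant ind-complex to it is null-homotopic. This property is preserved by filtered colimits. Morphisms with weakly contractible cone become invertible in the derived ind-category $ind({\mathcal D})$.

For finitely generated $\Gamma$, let $\ell^1_\lambda(\Gamma)$ be the convolution algebra with weight $\lambda^{|g|}$. We need one result of Puschnigg. His Approximation Theorem (\cite{Pu1}, 6.13; see also \cite{Pu2}, 3.5--3.8, and the proof of \cite{Pu4}, 5.11), applied to an exhaustion of a countable group $\Gamma$ by finite sets, states that
\begin{equation}\label{approx}
\lim_{\Gamma'}\,\lim_{\lambda\to1}CC_*^\omega(\ell^1_\lambda(\Gamma'))\longrightarrow{\mathcal{CC}}_*(\ell^1(\Gamma))
\end{equation}
is an isomorphism in $ind({\mathcal D})$. Here $\Gamma'$ runs over the finitely generated subgroups. This uses only the approximation property of the Banach space $\ell^1(\Gamma)$.

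\subsection{The calculation}

The following statement contains Theorem \ref{main}. We regard a graded vector space as the ind-complex of its finite dimensional graded subspaces, with zero differential.

\begin{theorem}\label{derived}
For every countable group $\Gamma$ there is a natural isomorphism
$$\Psi:\,{\mathcal{CC}}_*(\ell^1(\Gamma))\overset{\simeq}{\longrightarrow}H_*(\Gamma,\C\Gamma_{tors})$$
in the derived ind-category.
\end{theorem}

\begin{proof}
Suppose first that $\Gamma$ is finitely generated. We have $\lfloor q/2\rfloor!\leq\sqrt{q!}\leq2^q\lfloor q/2\rfloor!$, and $0\leq L-\sum|g_i|\leq q+1$ in degree $q$. Comparing norms, we obtain
$${\mathcal C}_*(\Gamma)=\lim_{\lambda\to1}CC_*^\omega(\ell^1_\lambda(\Gamma)).$$
Consider the morphisms
\begin{equation}\label{zigzag}
{\mathcal C}_*(\Gamma)\overset{i}{\longleftarrow}\lim_{R\to\infty}{\mathcal C}_*^R(\Gamma)\overset{\pi}{\longrightarrow}\indlim{R\to\infty}C_*^R(\Gamma).
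\end{equation}
The cone of $\pi$ is weakly contractible by Proposition \ref{rips}.

The cone of $i$ is the formal limit of the cones of the inclusions $CC_{*,\ep}^R\to CC_{*,\ep}$. Fix $(R,\ep)$ and apply Theorem \ref{loc} with $\ep/2$. For large $R'$ and small $\ep'$, the operator $H$ is a continuous homotopy of maps of pairs
$$(CC_{*,\ep},CC_{*,\ep}^R)\longrightarrow(CC_{*,\ep'},CC_{*,\ep'}^{R'}).$$
It joins the structure map to a map which factors through the pair $(CC_{*,\ep'}^{R'},CC_{*,\ep'}^{R'})$, whose cone is contractible. So the cone of $i$ is weakly contractible.

Homomorphisms of finitely generated groups are Lipschitz, so \eqref{zigzag} is natural. For a countable group, take the colimit of \eqref{zigzag} over the finitely generated subgroups and use \eqref{approx}. The right hand term is the system of finite dimensional subcomplexes of a complex of vector spaces. It is therefore homotopy equivalent to its homology, which is given by \eqref{hom}.
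\end{proof}

\begin{remark}\label{bass}
By the proof, the Chern character of an idempotent matrix over $\ell^1(\Gamma)$ is homologous to a cycle in some ${\mathcal C}_*^R(\Gamma')$. The degree zero part of such a cycle is a finite combination of torsion elements. This recovers the $\ell^1$-Bass conjecture, proved in \cite{OA2}.
\end{remark}

\subsection{Assembly maps}

We recall the known facts which will be used.
\begin{itemize}
\item[(i)] The $\ell^1$-assembly map is natural for group homomorphisms and compatible with exterior products by $K_0(\C U)$ for finite $U$ (see \cite{La}, \cite{BEL}).
\item[(ii)] Let $v$ generate the finite subgroup $U$. Put $\delta_v=\sum_\chi\chi(v)[p_\chi]\in K_0(\C U)\otimes\C$, where $p_\chi$ is the idempotent of the character $\chi$. Note that $\sum_\chi\chi(v)p_\chi=v$. Exterior product with $\delta_v$, followed by the multiplication $m:Z_v\times U\to\Gamma$, yields an isomorphism \cite{Lu}
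$$\bigoplus_{[v]\subset\Gamma_{tors}}K_*(BZ_v)\otimes\C\overset{\simeq}{\longrightarrow}K_*^\Gamma(\underline{E\Gamma})\otimes\C .$$
\item[(iii)] Every finite connected complex receives a homology isomorphism from a finite locally $CAT(0)$ cube complex \cite{Le}. The fundamental group of the latter is torsion free and combable, so all its complex cohomology classes have representatives of polynomial growth \cite{Me}.
\item[(iv)] Let $c$ be an invariant alternating $q$-cocycle of polynomial growth on a finitely generated group $G$. Let $\varphi_c(\sigma')=c(x_0,\ldots,x_q)$ for $q$-simplices with twist $e$, and let $\varphi_c$ vanish on the other basis elements. The higher index theorem \cite{CM} gives
$$\varphi_c(ch\,\mu(y))=a_q\langle c,ch_q(y)\rangle,\qquad y\in K_*(BG),$$
with constants $a_q\neq0$ depending only on $q$. (The odd case reduces to the even one by taking the product with a circle.)
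\end{itemize}

\begin{theorem}\label{bost}
Let $\Gamma$ be countable, $v\in\Gamma_{tors}$ and $y\in K_*(BZ_v)\otimes\C$. Then
\begin{equation}\label{index}
\Psi\big(ch\,\mu(m_*(y\times\delta_v))\big)=\sum_qa_q\,ch_q(y)\ \in\ H_*(Z_v,\C)\subset H_*(\Gamma,\C\Gamma_{tors}).
\end{equation}
Consequently $ch\circ\mu:K_*^\Gamma(\underline{E\Gamma})\otimes\C\to HC_*^{loc}(\ell^1(\Gamma))$ is bijective.
\end{theorem}

\begin{proof}
The class $y$ comes from a finite subcomplex of $BZ_v$. So $y=f_*y'$, where $f:G\to Z_v$ is a homomorphism from a group $G$ as in (iii). By the naturality of $\Psi$, $ch$ and $\mu$, it suffices to prove \eqref{index} for the class $y'\times\delta_v$ of the group $G\times U$.

The torsion elements of $G\times U$ are the $(e,w)$, $w\in U$. Each contributes a summand $H_*(G,\C)$ to \eqref{hom}. Let $c$ be as in (iv). Define $\varphi_{c,w}$ in the same way as $\varphi_c$, using the simplices with twist $(e,w)$ and the projections of their vertices to $G$. This is a continuous cocycle on ${\mathcal C}_*(G\times U)$. On small simplices it is the composition of $\pi$ with the pairing of $c$ and the summand of $w$. By \eqref{zigzag}, therefore,
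$$\varphi_{c,w}(z)=\langle c,\Psi(z)_w\rangle\qquad\text{for all }z\in HC_*^{loc}(\ell^1(G\times U)).$$
For an idempotent $p=\sum_wp(w)w\in\C U$, the class $\mu(y'\times[p])$ is the image of $\mu(y')$ under the homomorphism $a\mapsto a\otimes p$. This homomorphism pulls $\varphi_{c,w}$ back to $p(w)\varphi_c$. Hence
$$\varphi_{c,w}\big(ch\,\mu(y'\times\delta_v)\big)=\begin{cases}a_q\langle c,ch_q(y')\rangle,&w=v,\\0,&w\neq v.\end{cases}$$
By (iii) this proves \eqref{index}. The last assertion follows from (ii), Theorem \ref{derived}, and the bijectivity of the complexified homological Chern character.
\end{proof}

This proves Theorem \ref{second} a). For part b), let ${\mathcal A}(\Gamma)$ be Lafforgue's completion of $\C\Gamma$ for the norm $\|\,|a|\,\|_{C^*_r(\Gamma)}$, where $|a|$ is the pointwise absolute value. The passage from $\ell^1(\Gamma)$ to ${\mathcal A}(\Gamma)$ follows \cite{Pu2} and \cite{JO}.

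\begin{cor}
For every countable group, the assembly map $K_*(B\Gamma)\to K_*({\mathcal A}(\Gamma))$ is rationally injective. If $\Gamma$ is finitely generated and has the rapid decay property, the same holds for $K_*(B\Gamma)\to K_*(C^*_r(\Gamma))$.
\end{cor}

\begin{proof}
Let $y$ lie in the kernel of the first map. As $K$-theory commutes with direct limits of Banach algebras, we may suppose that $\Gamma$ is finitely generated. Let ${\mathcal A}_\lambda$ be the completion of $\C\Gamma$ for the submultiplicative norm $\|\widetilde a\|_{C^*_r(\Gamma)}$, where $\widetilde a(g)=\lambda^{|g|}|a(g)|$. Then $\ell^1(\Gamma)$ and ${\mathcal A}(\Gamma)$ are the Banach direct limits of the $\ell^1_\lambda(\Gamma)$ and of the ${\mathcal A}_\lambda$. So, for $\lambda$ close to $1$, the class $\mu(y)$ lifts to an element of $K_*(\ell^1_\lambda(\Gamma))$ which vanishes in $K_*({\mathcal A}_\lambda)$. Now
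$$\sum_{g_0\cdots g_n=e}\widetilde a_0(g_0)\cdots\widetilde a_n(g_n)=(\widetilde a_0*\cdots*\widetilde a_n)(e)\leq\prod_{i}\|a_i\|_{{\mathcal A}_\lambda}.$$
Hence the projection of $CC_*^\omega(\ell^1_\lambda(\Gamma))$ onto the summand with twist $e$ factors through $CC_*^\omega({\mathcal A}_\lambda)$. So the corresponding component of $ch\,\mu(y)$ vanishes. By \eqref{index} with $v=e$, the class $y$ is torsion.

If $\Gamma$ has the rapid decay property, the algebra of rapidly decreasing functions is dense and closed under holomorphic functional calculus in $C^*_r(\Gamma)$ \cite{Jo}, and therefore also in the intermediate algebra ${\mathcal A}(\Gamma)$. Thus $K_*({\mathcal A}(\Gamma))\simeq K_*(C^*_r(\Gamma))$, and the second assertion follows.
\end{proof}

\end{document}
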